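# Effective Hamiltonians of high-temperature quantum Gibbs states are local in diameter but not in volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether the logarithm of a marginal of a high-temperature quantum Gibbs state is a quasi-local Hamiltonian has been open since a gap was found in the cluster expansion of Kuwahara, Kato and Brandão. We settle both standard forms of the question. In every dimension, above an explicit temperature, every marginal has an effective Hamiltonian whose terms decay exponentially in their diameter. Exponential decay in the number of sites is false: it fails at every temperature for a translation-invariant qubit model on $\mathbb Z^2$ with one spin traced out. In two dimensions the optimal decay is $\exp(-\Theta(|X|^{1/2}))$. The positive result treats the partial trace as a heat flow and adapts the Wiener-algebra Lyapunov inequality that Liu and Strain used for $h_t=\Delta e^{-\Delta h}$.

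## 1. The problem and previous results

Let $\Lambda$ be a finite set of sites, each carrying a finite-dimensional Hilbert space. Let $\mathcal A_X$ be the algebra of operators supported in $X\subset\Lambda$. Operators on a subsystem are extended by the identity, and $\|\cdot\|$ is the operator norm. Let $E_x$ be the normalized partial trace over $x$, and put $E_T=\prod_{x\in T}E_x$.

Consider $H=\sum_X\Phi_X$ with $\Phi_X=\Phi_X^*\in\mathcal A_X$, and put $H_L=\sum_{X\subset L}\Phi_X$. The marginal $\rho_L$ of the Gibbs state $\rho\propto e^{-\beta H}$ is proportional to
$$Z_L=E_{\Lambda\setminus L}\,e^{-\beta H}.$$
We call $K_L=-\log Z_L$ the *effective Hamiltonian*. Up to normalization, it is also known as the entanglement Hamiltonian or the Hamiltonian of mean force.

For a short-range interaction on $\mathbb Z^D$ and small $\beta$, one asks whether $K_L=\sum_X\Psi_X$, with $\Psi_X\in\mathcal A_X$, so that one of the following holds uniformly in $\Lambda$ and $L$.

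* **Diameter form.** The terms decay exponentially in the diameter of $X$, and $K_L-\beta H_L$ is exponentially concentrated near the boundary of $L$.
* **Volume form.** The quantity $\max_x\sum_{X\ni x}e^{c|X|}\|\Psi_X\|$ is bounded for some $c>0$.

**Previous results on $K_L$.** Kuwahara, Kato and Brandão [2, Theorem 2] stated that $K_L-\beta H_L$ can be approximated, with error $e^{-\Omega(\ell)}$ per boundary site, by a sum of terms that lie within distance $\ell$ of the boundary and act on $O(\ell)$ spins each. Their noncommutative cluster expansion turned out to have a convergence problem; see the erratum to [2], and [3, 5]. The best proved results that I know are these.

* Bluhm, Capel and Pérez-Hernández [3] obtain decay in both diameter and volume when the interaction terms and all their partial traces commute. They leave the noncommuting case open.
* Kuwahara [4] obtains boundary localization for intervals in one dimension, at all temperatures. He lists the high-temperature problem as open.

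Locality of effective Hamiltonians is taken as a hypothesis in [3, 11, 12]. In [3, 12] the hypothesis includes exponential decay in the number of sites.

**Previous results on conditional mutual information.** More is known about $I(A:C|B)$, which is the expectation in $\rho$ of
$$\mathbf I(A:C|B)=\log\rho_{ABC}+\log\rho_B-\log\rho_{AB}-\log\rho_{BC}.$$
For $A\cup B\cup C=\Lambda$, decay was proved at all temperatures with exponentially large prefactors in [4, 6, 7], and at high temperature with prefactor $|A||C|$ in [8]. Long-range systems are treated in [10].

For arbitrary disjoint regions the best result is due to Kim, Yang and Lee [9]. For $k$-body interactions of range $r$ and unit strength, with local dimension $q$, they prove
$$I(A:C|B)\lesssim\min(|\partial A|,|\partial C|)\,e^{-\operatorname{dist}(A,C)/r}\qquad\text{for }\beta\le\big(8ek(2q)^ke^{2k+1}\big)^{-1}.$$
Their method avoids expanding $\log\rho_L$. Bounds on this expectation do not by themselves give locality of $K_L$ [4].

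## 2. New results

Fix any metric $d$ on $\Lambda$, write $\operatorname{diam}$ for the $d$-diameter, and fix $\lambda>0$. Put
$$J=\max_x\sum_{X\ni x}e^{2\lambda|X|+\operatorname{diam}X}\|\Phi_X\|,\qquad \kappa=1-e^{-\lambda}.$$
Our high-temperature condition is
$$\eta:=\frac{3\beta J}{\lambda\kappa}\le\frac1{10}.\tag{H}$$

**Theorem 1 (Markov property in operator norm).** Assume (H).

(a) For all disjoint $A,B,C\subset\Lambda$,
$$\|\mathbf I(A:C|B)\|\le8\eta\sum_{a\in A}e^{-d(a,C)}.$$

(b) For $X\subset L'\subset L\subset\Lambda$, $O\in\mathcal A_X$ and $t\in\mathbb R$,
$$\|\rho_L^{it}O\rho_L^{-it}-\rho_{L'}^{it}O\rho_{L'}^{-it}\|\le12\eta\,\|O\|\,e^{|t|}\sum_{x\in X}e^{-d(x,L\setminus L')}.$$

For example, consider a $k$-body interaction of range $r$ on any graph, with $\sum_{X\ni x}\|\Phi_X\|\le1$ for all $x$. Take $\lambda=1/k$ and $d=\mu\operatorname{dist}$. Since $\kappa\ge(1-e^{-1})/k$, we have $\eta\le36k^2\beta e^{\mu r}$. For $\beta<\beta_0:=1/(360k^2)$, the choice $e^{\mu r}=\beta_0/\beta$ gives
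$$I(A:C|B)\le\|\mathbf I(A:C|B)\|\le\sum_{a\in A}(\beta/\beta_0)^{\operatorname{dist}(a,C)/r}.\tag{1}$$

On $\mathbb Z^D$ we use the $\ell^\infty$ distance $|x-y|$, and $\partial A$ denotes the set of sites of $A$ at distance $1$ from $\mathbb Z^D\setminus A$. A shortest path from $a\in A$ to $C$ passes through $\partial A$. So the sum in (1) is at most
$$|\partial A|\,e^{-\mu\operatorname{dist}(A,C)}\sum_{z\in\mathbb Z^D}e^{-\mu|z|}.$$
Thus a boundary law like that of [9] holds in operator norm, with a threshold that is polynomial in $k$ and independent of $q$. The choice $d=\alpha\log(1+\operatorname{dist})$ covers power-law interactions.

Let $Q(y,n)=\{x\in\mathbb Z^D:|x-y|\le n\}$.

**Theorem 2 (the diameter form is true).** Let $\Lambda\subset\mathbb Z^D$, and assume (H) with $d(x,y)=\mu|x-y|$. Let $L\subset\Lambda$ be arbitrary.

(a) We have
$$K_L=K_\emptyset+\sum_{y\in L}\sum_{n\ge0}\Psi^L_{y,n},\qquad\|\Psi^L_{y,n}\|\le8\eta e^{-\mu n}.$$
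Here $K_\emptyset$ is a scalar. Each $\Psi^L_{y,n}$ is self-adjoint, is supported in $L\cap Q(y,n)$, and depends on $L$ only through $L\cap Q(y,n)$.

(b) For some scalar $c_L$,
$$K_L=\beta H_L+c_L+\sum_{(y,n)}\Theta_{y,n},\qquad\|\Theta_{y,n}\|\le17\eta e^{-\mu n}.$$
Each $\Theta_{y,n}$ is self-adjoint and supported in $L\cap Q(y,n)$, and only cubes meeting both $L$ and $\Lambda\setminus L$ occur. The terms with $n>\ell$ have total norm at most $17\eta|\partial L|\sum_{n>\ell}(2n+1)^De^{-\mu n}$.

In particular, (a) gives a decomposition with
$$\max_x\sum_{X\ni x}e^{c|X|^{1/D}}\|\Psi_X\|\le8\eta\sum_{n\ge0}(2n+1)^De^{c(2n+1)-\mu n}<\infty\qquad(0<c<\mu/2).\tag{2}$$
For $D=1$ this is the volume form. For $D\ge2$ the volume form fails.

**Theorem 3 (the volume form is false).** There is a translation-invariant, finite-range, six-body qubit interaction on $\mathbb Z^2$ with the following property. Let $\Lambda_R=\{0,\dots,R+1\}^2$, and let $K^R$ be the effective Hamiltonian of $\Lambda_R\setminus\{(0,0)\}$ for the Gibbs state on $\Lambda_R$. For every $\beta>0$ there is $\Gamma<\infty$ such that the following hold.

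(a) Let $\mathcal P_n$ be the linear span of all operators acting on at most $n$ sites. For infinitely many $n$,
$$\liminf_{R\to\infty}\ \inf_{M\in\mathcal P_n}\|K^R-M\|\ge e^{-\Gamma\sqrt n}.$$

(b) For any decompositions $K^R=\sum_X\Psi^R_X$ with $\Psi_X^R\in\mathcal A_X$,
$$\max_x\sum_{X\ni x}e^{\Gamma|X|^{1/2}}\|\Psi^R_X\|\longrightarrow\infty\qquad(R\to\infty).$$

So the boundary localization asserted in [2, Theorem 2] is true, with different constants. The assertion about $O(\ell)$-body terms is false, however high the temperature.

By (b), the exponent $1/D$ in (2) is optimal for $D=2$. The example embeds in $\mathbb Z^D$ for $D\ge3$. There the optimal exponent lies in $[1/D,1/2]$, and I do not determine it.

**Method.** Liu and Strain [1] study $h_t=\Delta e^{-\Delta h}$ by expanding the exponential in weighted Wiener algebras, where products become convolutions. They bound the nonlinearity by the dissipation times a function of the norm. This yields an inequality of the form
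$$N'+(1-f(N))\,\mathcal D\le0,$$
which gives a bound for all time under an explicit size condition.

A partial trace is the limit as $t\to\infty$ of a heat flow, along which $\partial_te^{-K}=\Delta e^{-K}$. We prove an inequality of Liu–Strain type for this flow. By Theorem 3, exponential volume weights cannot be propagated for $K$ itself. We propagate them for the exponentiated gradients $Ue^{-K}U^*e^{K}$ (Section 3). We then recover $K$ by a self-consistent Lieb–Robinson argument (Section 4). In classical statistical mechanics, flow equations in $\ell^1$ norms go back to Brydges and Kennedy [13].

## 3. A Lyapunov inequality for the partial trace

Condition (H) is assumed in Sections 3–5.

### 3.1 The algebra

Consider families $f=(f_X)_{X\subset\Lambda}$ with $f_X\in\mathcal A_X$. Define
$$\Sigma f=\sum_Xf_X,\qquad(f*f')_W=\sum_{X\cup Y=W}f_Xf'_Y,$$
so that $\Sigma(f*f')=\Sigma f\,\Sigma f'$. For a site $y$, put
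$$w_y(X)=e^{\lambda|X|+\operatorname{diam}(X\cup\{y\})},\qquad\|f\|_y=\sum_Xw_y(X)\|f_X\|.$$
The weights satisfy
$$w_y(X\cup Y)\le w_y(X)\,w_x(Y)\qquad(x\in X\cup\{y\}),\tag{3}$$
$$w_y(X\setminus\{x\})\le e^{-\lambda}w_y(X)\qquad(x\in X),\tag{4}$$
$$\sum_{x\in X\cup\{y\}}e^{-d(x,T)}\le\kappa^{-1}w_y(X)\,e^{-d(y,T)}\qquad(\emptyset\ne T\subset\Lambda).\tag{5}$$
Inequality (3) holds because $X\cup\{y\}$ and $Y\cup\{x\}$ intersect, and (4) is immediate. For (5), use the triangle inequality and $(n+1)e^{-\lambda n}\le\sum_{j\ge0}e^{-\lambda j}=1/\kappa$.

For an operator $O$, let
$$\|O\|_y=\min\{\|f\|_y:\Sigma f=O\}.$$
This is a norm, and it is submultiplicative by (3). It satisfies $\|O\|\le\|O\|_y=\|O^*\|_y$ and $\|1\|_y=1$.

Let $\mathcal G_x$ be the finite group of unitaries generated by the clock and shift matrices at $x$, and write $\sigma_V(O)=VOV^*$. The group acts irreducibly on the site, so $E_x=\operatorname{avg}_{V\in\mathcal G_x}\sigma_V$. For positive definite $Z$, put
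$$u_U(Z)=UZU^*Z^{-1}-1.$$
Call $Z$ **regular** if $\|u_U(Z)\|_y\le\kappa\eta$ for every site $y$ and every $U\in\mathcal G_y$.

### 3.2 The initial data

**Lemma 4.** The operator $e^{-\beta H}$ is regular.

*Proof.* This is the standard commutator estimate; compare [14, Theorem 6.2.4] and [3]. For $U\in\mathcal G_y$, Taylor expansion gives
$$u_U(e^{-\beta H})=\sum_{n\ge1}\frac{(-\beta)^n}{n!}\sum_{X_1,\dots,X_n}U\,[\Phi_{X_n},\dots[\Phi_{X_1},U^*]\dots].$$
Put $S_0=\{y\}$ and $S_j=S_{j-1}\cup X_j$. A term vanishes unless each $X_j$ meets $S_{j-1}$. In that case it is supported in $S_n=\bigcup_jX_j$, and
$$w_y(S_n)\le e^{-\lambda|S_n|}\prod_{j=1}^ne^{2\lambda|X_j|+\operatorname{diam}X_j}\le\frac{n!}{\lambda^n}\prod_{j=1}^n\frac{e^{2\lambda|X_j|+\operatorname{diam}X_j}}{|S_{j-1}|}.$$
The second step uses $e^{-s}\le n!/s^n$ and $|S_{j-1}|\le|S_n|$.

The nested commutator has norm at most $2^n\prod_j\|\Phi_{X_j}\|$. Summing over $X_n,\dots,X_1$ in that order gives
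$$\|u_U\|_y\le\sum_{n\ge1}(2\beta J/\lambda)^n.$$
Since $2\beta J/\lambda=\frac23\kappa\eta\le\frac1{15}$, this is at most $\kappa\eta$. ∎

### 3.3 The flow

For nonempty $T\subset\Lambda$, let $\Delta_T=\sum_{x\in T}(E_x-\mathrm{id})$. The map
$$e^{t\Delta_T}=\prod_{x\in T}\big(e^{-t}\,\mathrm{id}+(1-e^{-t})E_x\big)$$
is positive and unital, and it tends to $E_T$ as $t\to\infty$.

**Proposition 5.** Let $Z$ be regular. Then $e^{t\Delta_T}Z$ is regular for all $t\ge0$, and so is $E_TZ$. Moreover, for $U\in\mathcal G_y$,
$$\|u_U(Z)-u_U(E_TZ)\|\le3\eta\,e^{-d(y,T)}.\tag{6}$$

*Proof.* **Step 1: a closed equation.** Put $Z(t)=e^{t\Delta_T}Z>0$, $u_U=u_U(Z(t))$ and $M_U=1+u_U$, so that $\sigma_UZ(t)=M_UZ(t)$.

The map $\sigma_U$ commutes with every $E_x$; for $x=y$, both compositions equal $E_y$. Therefore
$$\partial_t\big(M_UZ(t)\big)=\Delta_T\big(M_UZ(t)\big)=\sum_{x\in T}\operatorname*{avg}_{V\in\mathcal G_x}\big(\sigma_V(M_U)M_V-M_U\big)Z(t).$$
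Also $\partial_tZ(t)=\sum_{x\in T}\operatorname{avg}_{V\in\mathcal G_x}(M_V-1)Z(t)$. The product rule now gives
$$\begin{aligned}\partial_tu_U&=\sum_{x\in T}\operatorname*{avg}_{V\in\mathcal G_x}(\sigma_Vu_U-u_U)(1+u_V)\\&=\Delta_Tu_U+\sum_{x\in T}\operatorname*{avg}_{V\in\mathcal G_x}(\sigma_Vu_U-u_U)\,u_V.\end{aligned}\tag{7}$$
This is a noncommutative Burgers equation, obtained by a Cole–Hopf substitution.

**Step 2: lifting to families.** Define
$$(\hat\Delta f)_X=-|X\cap T|\,f_X+\sum_{x\in T\setminus X}E_xf_{X\cup\{x\}},\qquad(\nabla_Vf)_X=\sigma_Vf_X-f_X.$$
Both expressions lie in $\mathcal A_X$, and $\Sigma\hat\Delta f=\Delta_T\Sigma f$. For $V\in\mathcal G_x$, we have $(\nabla_Vf)_X=0$ unless $x\in X$.

For each pair $(y,U)$ with $U\in\mathcal G_y$, choose a family $f^U(0)$ with $\Sigma f^U(0)=u_U(Z)$ and $\|f^U(0)\|_y\le\kappa\eta$. Solve the finite polynomial system
$$\partial_tf^U=\hat\Delta f^U+\sum_{x\in T}\operatorname*{avg}_{V\in\mathcal G_x}(\nabla_Vf^U)*f^V.\tag{8}$$
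Applying $\Sigma$ turns (8) into (7). By uniqueness for (7), $\Sigma f^U(t)=u_U(Z(t))$ as long as the solution of (8) exists.

**Step 3: the Lyapunov inequality.** For $U\in\mathcal G_y$ put
$$N_U=\|f^U\|_y,\qquad\mathcal D_U=\sum_X|X\cap T|\,w_y(X)\|f^U_X\|.$$
Let $\bar N$ be the maximum of $N_U$ over all pairs $(y,U)$. These functions of $t$ are locally Lipschitz.

If $\partial_tf_X=-jf_X+R_X$, then $\partial_t\|f_X\|\le-j\|f_X\|+\|R_X\|$ almost everywhere. We apply this to (8) and sum with the weights $w_y(X)$.

* The diagonal part of $\hat\Delta$ contributes $-\mathcal D_U$.
* By (4), the other part of $\hat\Delta$ contributes at most $e^{-\lambda}\mathcal D_U$.
* By (3), the quadratic term contributes at most
$$\sum_{x\in T}\sum_{X\ni x}2w_y(X)\|f^U_X\|\,\bar N=2\bar N\mathcal D_U.$$

Hence, almost everywhere,
$$N_U'+(\kappa-2\bar N)\,\mathcal D_U\le0.\tag{9}$$

Initially $\bar N\le\kappa/10$, and every $N_U$ is nonincreasing while $\bar N<\kappa/2$. By continuity, the bound $\bar N\le\kappa\eta$ persists. So the solution is global and every $Z(t)$ is regular. Letting $t\to\infty$ shows that $E_TZ$ is regular. Integrating (9), with $\kappa-2\bar N\ge\frac45\kappa$, gives
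$$\int_0^\infty\mathcal D_U\,dt\le\tfrac54\eta.$$

**Step 4: the change in $u_U$.** If $X$ meets $T$, then $w_y(X)\ge e^{d(y,T)}$. The first line of (7) therefore gives
$$\|\partial_tu_U\|\le2(1+\bar N)\sum_X|X\cap T|\,\|f^U_X\|\le\tfrac{11}5\,e^{-d(y,T)}\mathcal D_U.$$
Integrating over $t\ge0$ proves (6). ∎

## 4. Passing to the logarithm

We use the probability density $g(s)=\frac\pi4\operatorname{sech}^2(\pi s/2)$. It satisfies
$$\int_{\mathbb R}g(s)e^{i\omega s}ds=\frac\omega{\sinh\omega}\quad(|\operatorname{Im}\omega|<\pi),\qquad\int_{\mathbb R}g(s)e^{|s|}ds\le\frac2{\sin1}<\frac52.\tag{10}$$
The first formula is a standard Fourier transform. The second follows from the first at $\omega=i$, because $e^{|s|}\le2\cosh s$. Filters of this kind are familiar from quantum belief propagation [15].

For $Z>0$, write $\tau^Z_s(O)=Z^{is}OZ^{-is}$.

**Lemma 6.** (i) For $Z>0$ and a unitary $U$,
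$$[\log Z,U]=\int g(s)\,\tau^Z_s\big(G_U(Z)\big)\,ds,\qquad G_U(Z):=\tfrac12\big(Uu_{U^*}(Z)-u_U(Z)^*U\big).$$

(ii) If $Y(\theta)>0$ is differentiable and $\xi=(\partial_\theta Y)Y^{-1}$, then
$$\partial_\theta\log Y=\int g(s)\,\tau_s^Y\Big(\frac{\xi+\xi^*}2\Big)\,ds.$$

*Proof.* Work in an eigenbasis of $Z$, or of $Y$, with eigenvalues $z_i$, and put $\omega=\log(z_i/z_j)$. By (10), the map $\int g(s)\tau_s\,ds$ multiplies the $(i,j)$ entry by $\omega/\sinh\omega$.

For (i), $G_U(Z)=\frac12(ZUZ^{-1}-Z^{-1}UZ)$ has entries $U_{ij}\sinh\omega$, while $[\log Z,U]$ has entries $U_{ij}\,\omega$.

For (ii), $\frac12(\xi+\xi^*)$ has entries $(\partial_\theta Y)_{ij}(z_i+z_j)/(2z_iz_j)$. Multiplying by $\omega/\sinh\omega$ gives
$$(\partial_\theta Y)_{ij}\,\frac{\log z_i-\log z_j}{z_i-z_j},$$
where the quotient means $1/z_i$ if $z_i=z_j$. This is the usual formula for the derivative of the matrix logarithm. ∎

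Part (i) expresses the generator of $\tau^Z$ through $\tau^Z$ itself, applied to a quasi-local operator. This lets us prove a Lieb–Robinson bound [16] before knowing that $\log Z$ is local.

**Proposition 7.** Let $Z$ be regular, $T\ne\emptyset$ and $Z'=E_TZ$. Put $\delta_t=\tau^Z_t-\tau_t^{Z'}$. Then
$$\|\delta_t(O)\|\le12\eta\,\|O\|\,e^{|t|}\sum_{x\in X}e^{-d(x,T)}\qquad(O\in\mathcal A_X),\tag{11}$$
$$\|\delta_t(O)\|\le12\eta\,\kappa^{-1}\|O\|_y\,e^{|t|-d(y,T)}\qquad(\text{all }O\text{ and }y).\tag{12}$$

*Proof.* Define
$$S=\sup\big\{e^{d(y,T)-|t|}\,\|\delta_t(U)\|:\ t\in\mathbb R,\ y\in\Lambda,\ U\in\mathcal G_y\big\}.$$
This is finite, since $\Lambda$ is finite and $\|\delta_t(U)\|\le2$.

Put $W=(Z')^{-it}Z^{it}$. Then $\|\delta_t(O)\|=\|[W,O]\|$ for every $O$. Averaging over $\mathcal G_x$ gives $\|W-E_xW\|\le Se^{|t|-d(x,T)}$.

An operator $O\in\mathcal A_X$ commutes with $E_XW$, and telescoping gives $\|W-E_XW\|\le\sum_{x\in X}\|W-E_xW\|$. Thus
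$$\|\delta_t(O)\|\le2S\|O\|e^{|t|}\sum_{x\in X}e^{-d(x,T)}\qquad(O\in\mathcal A_X).\tag{13}$$

Now let $O=\Sigma f$ be arbitrary, and let $V_1,V_2$ be unitaries at $y$. Apply (13) to each $V_1f_XV_2\in\mathcal A_{X\cup\{y\}}$, use (5), and minimize over $f$. This gives
$$\|\delta_t(V_1OV_2)\|\le2S\kappa^{-1}\|O\|_y\,e^{|t|-d(y,T)}.\tag{14}$$
It remains to show that $S\le6\eta$.

For $U\in\mathcal G_y$, Lemma 6(i) applied to $Z$ and to $Z'$ gives
$$\partial_t\delta_t(U)=i\int g(s)\Big[\delta_{t+s}\big(G_U(Z)\big)+\tau^{Z'}_{t+s}\big(G_U(Z)-G_U(Z')\big)\Big]ds.$$
By (14) and regularity, the first term in the bracket has norm at most $2S\eta\,e^{|t|+|s|-d(y,T)}$. By (6), the second has norm at most $3\eta\,e^{-d(y,T)}$. Using (10),
$$\|\partial_t\delta_t(U)\|\le(5\eta S+3\eta)\,e^{|t|-d(y,T)}.$$
Since $\delta_0=0$, integration gives $S\le5\eta S+3\eta\le S/2+3\eta$. Hence $S\le6\eta$. ∎

**Proposition 8.** Put $F_a(Z)=\log E_aZ-\log Z$. If $Z$ is regular and $T\neq\emptyset$, then
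$$\|F_a(Z)\|\le2\eta,\qquad\|F_a(Z)-F_a(E_TZ)\|\le8\eta\,e^{-d(a,T)}.$$

*Proof.* Let $v=\operatorname{avg}_{U\in\mathcal G_a}u_U(Z)$, so that $\|v\|_a\le\kappa\eta\le\frac1{10}$. For $0\le\theta\le1$ put
$$Y=(1-\theta)Z+\theta E_aZ=(1+\theta v)Z.$$
By Proposition 5 for the set $\{a\}$, with $\theta=1-e^{-t}$, each $Y$ is regular. Moreover
$$\xi=(\partial_\theta Y)Y^{-1}=v(1+\theta v)^{-1},$$
and the Neumann series gives $\|\xi\|_a\le\frac{10}9\kappa\eta$. Since $F_a(Z)=\int_0^1\partial_\theta\log Y\,d\theta$, Lemma 6(ii) gives the first bound.

Define $v',Y',\xi'$ in the same way from the regular operator $E_TZ$. Then $Y'=E_TY$, and
$$\xi-\xi'=(1+\theta v)^{-1}(v-v')(1+\theta v')^{-1}.$$
By (6), $\|\xi-\xi'\|\le(\frac{10}9)^2\,3\eta\,e^{-d(a,T)}\le4\eta\,e^{-d(a,T)}$. By (12) applied to $Y$, and by (10),
$$\int g(s)\Big\|(\tau^Y_s-\tau_s^{Y'})\Big(\frac{\xi+\xi^*}2\Big)\Big\|ds\le\frac52\cdot12\eta\cdot\frac{10}9\eta\,e^{-d(a,T)}\le4\eta\,e^{-d(a,T)}.$$
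Lemma 6(ii) now gives $\|\partial_\theta\log Y-\partial_\theta\log Y'\|\le8\eta e^{-d(a,T)}$. Integrate over $\theta$. ∎

## 5. Proofs of Theorems 1 and 2

By Lemma 4 and Proposition 5, every $Z_L$ is regular.

**Proof of Theorem 1.** Both parts are trivial if $C$, respectively $L\setminus L'$, is empty. Otherwise, part (b) is (11) with $Z=Z_L$ and $T=L\setminus L'$.

For (a), note that
$$\log\rho_L=\log Z_L+\log\dim\mathcal H_{\Lambda\setminus L}-\log\operatorname{Tr}e^{-\beta H}.$$
The scalar terms cancel in $\mathbf I(A:C|B)$. Write $A=\{a_1,\dots,a_p\}$ and $Z^{(j)}=E_{\{a_1,\dots,a_j\}}Z_{ABC}$. Telescoping gives
$$\mathbf I(A:C|B)=\sum_{j=1}^p\Big(F_{a_j}(E_CZ^{(j-1)})-F_{a_j}(Z^{(j-1)})\Big).$$
Apply Proposition 8 to each term. ∎

**Proof of Theorem 2.** (a) Order $\mathbb Z^D$ lexicographically, and put $L_y=\{x\in L:x<y\}$. For $y\notin X$, let
$$\varphi_y(X)=K_{X\cup\{y\}}-K_X=F_y(Z_{X\cup\{y\}}).$$
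Then $K_L-K_\emptyset=\sum_{y\in L}\varphi_y(L_y)$. Define $\Psi^L_{y,0}=\varphi_y(\emptyset)$ and, for $n\ge1$,
$$\Psi^L_{y,n}=\varphi_y\big(L_y\cap Q(y,n)\big)-\varphi_y\big(L_y\cap Q(y,n-1)\big).$$
These terms sum over $n$ to $\varphi_y(L_y)$, and they have the stated support and dependence on $L$.

The norm bound is Proposition 8. For $n\ge1$ we take $T=\{x\in L_y:|x-y|=n\}$; if this set is empty, the term is zero.

(b) Put $\Psi^L_{y,n}=0$ for $y\notin L$. Apply $E_{\Lambda\setminus L}$ to the decomposition (a) of $K_\Lambda=\beta H$, and subtract:
$$K_L-\beta E_{\Lambda\setminus L}H=\sum_{y\in\Lambda}\sum_{n\ge0}\big(\Psi^L_{y,n}-E_{\Lambda\setminus L}\Psi^\Lambda_{y,n}\big).$$
A summand vanishes if $Q(y,n)$ misses $\Lambda\setminus L$, and it is a scalar if $Q(y,n)$ misses $L$. Every summand has norm at most $16\eta e^{-\mu n}$.

Up to a scalar, $\beta E_{\Lambda\setminus L}H-\beta H_L$ is the sum of $\beta E_{\Lambda\setminus L}\Phi_X$ over the sets $X$ that meet both $L$ and $\Lambda\setminus L$. Assign such an $X$ to the pair $(y,n)$, where $y=\min X$ and $n$ is the $\ell^\infty$-diameter of $X$. Then $X\subset Q(y,n)$. The terms assigned to $(y,n)$ have total norm at most $\beta Je^{-2\lambda-\mu n}\le\eta e^{-\mu n}$. Adding them to the corresponding summand defines $\Theta_{y,n}$.

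Finally, each cube that occurs contains a site of $\partial L$. So at most $|\partial L|(2n+1)^D$ cubes of radius $n$ occur. ∎

## 6. The counterexample

The model has an invariant subspace spanned by Young diagrams. Inside it we find a harmonic oscillator whose $n$-th level has $n$ flipped spins. Fast decay in the number of sites would force an explicit function to be holomorphic in a large disc, and we show that it is not.

Young-diagram dynamics appears in the study of Ising interfaces [17]. The link between Hermite coefficients and analyticity is classical [18]. Bouch [19] found a related failure of locality in two dimensions, for complex-time evolution.

### 6.1 The model

Let $\mathsf n_x=|1\rangle\langle1|$ at the site $x\in\mathbb Z^2$, and let $\mathsf X_x$ be the spin flip. Define
$$h_x=-(2\mathsf n_{x-e_1-e_2}-1)\;\mathsf n_{x-e_1}\mathsf n_{x-e_2}\;\mathsf X_x\;(1-\mathsf n_{x+e_1})(1-\mathsf n_{x+e_2}).$$
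The six factors act on different sites, so $h_x$ is self-adjoint. The Hamiltonian in $\Lambda_R$ is $H=\sum_{x\in\{1,\dots,R\}^2}h_x$.

The site $o=(0,0)$ enters only through the sign $2\mathsf n_o-1$ in $h_{(1,1)}$. Let $H^\pm$ be $H$ with this sign replaced by $\pm1$. Then
$$e^{-K^R}=\tfrac12\big(e^{-\beta H^+}+e^{-\beta H^-}\big).$$

A Young diagram is a finite subset of $\{1,2,\dots\}^2$ that is downward closed in the coordinatewise order. For a diagram $\nu\subset\{1,\dots,R\}^2$, let $|\nu\rangle$ be the basis state on $\Lambda_R\setminus\{o\}$ that equals $1$ on $\nu$ and on the coordinate axes, and $0$ elsewhere. Write $\square=\{(1,1)\}$.

On $|\nu\rangle$, the four projectors in $h_x$ all equal $1$ exactly when adding or removing the box $x$ gives another diagram. In that case the site $x-e_1-e_2$ is occupied, provided $x\ne(1,1)$.

Hence the span of the states $|\nu\rangle$ is invariant under $H^\pm$. On this span, $-H^+$ is the adjacency matrix $\mathsf A_R$ of the graph of diagrams in the $R\times R$ square, where two diagrams are adjacent if they differ by one box. The operator $-H^-$ is the same matrix with the sign of the edge $\{\emptyset,\square\}$ reversed. This is the only edge at $\emptyset$, so
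$$-H^-=(2P-1)\mathsf A_R(2P-1),\qquad P=1-|\emptyset\rangle\langle\emptyset|.$$
Averaging the two exponentials removes the blocks that are off-diagonal with respect to $P$. Therefore
$$-K^R|\square\rangle=(\log\mathsf M_R)|\square\rangle,\qquad\mathsf M_R=Pe^{\beta\mathsf A_R}P\ \text{ acting on }\operatorname{ran}P.\tag{15}$$

### 6.2 The oscillator

On the span of all Young diagrams, let $\mathsf a^\dagger$ add a box in all possible ways, and let $\mathsf a$ remove one. Then $\mathsf a\mathsf a^\dagger-\mathsf a^\dagger\mathsf a=1$ [20]. It follows that
$$\phi_n=(n!)^{-1/2}(\mathsf a^\dagger)^n|\emptyset\rangle$$
is a unit vector supported on diagrams with $n$ boxes, and that
$$(\mathsf a+\mathsf a^\dagger)\phi_n=\sqrt{n+1}\,\phi_{n+1}+\sqrt n\,\phi_{n-1}.$$

This is the recurrence of the orthonormal Hermite polynomials $p_n$ of the standard Gaussian measure $\gamma$. So $\phi_n=p_n(\mathsf a+\mathsf a^\dagger)|\emptyset\rangle$, and the moments of $\gamma$ count closed walks from $\emptyset$ in the graph of all diagrams. Every diagram with at most $R$ boxes fits in the square, so $\phi_n=p_n(\mathsf A_R)|\emptyset\rangle$ for $n\le R$.

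For $n\le R$, put
$$b_{n,R}=-\langle\phi_n|K^R|\square\rangle.$$

**Lemma 9.** Define
$$c(s)=\frac{\int x\,(e^{\beta x}+s)^{-1}d\gamma(x)}{\int(e^{\beta x}+s)^{-1}d\gamma(x)},\qquad F(w)=\int_0^\infty\frac{c(s)}{e^w+s}\,ds.$$
Then $|c(s)|\le C_\beta/(1+s)$, the function $F$ is holomorphic for $|\operatorname{Im}w|<\pi$, and $F(\beta\,\cdot)\in L^2(\gamma)$. For $n\ge3$,
$$b_n:=\lim_{R\to\infty}b_{n,R}=\int p_n(x)F(\beta x)\,d\gamma(x).$$

*Proof.* Let $\gamma_R$ be the spectral measure of $\mathsf A_R$ at $|\emptyset\rangle$. Its $j$-th moment counts the closed walks of length $j$ that stay in the square. So it lies between $0$ and the $j$-th moment of $\gamma$, and equals the latter for $j\le2R$.

In particular, the odd moments vanish, $\int e^{tx}d\gamma_R\le e^{t^2/2}$ for real $t$, and $\gamma_R\to\gamma$ weakly. Hence integrals of continuous functions of at most exponential growth converge.

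Identify the cyclic subspace of $|\emptyset\rangle$ with $L^2(\gamma_R)$. Then $|\emptyset\rangle$ is the function $1$, $|\square\rangle$ is the function $x$, and $P$ subtracts the mean. The mean-zero functions form an invariant subspace of $\mathsf M_R$.

Define $c_R$ like $c$, with $\gamma_R$ in place of $\gamma$. For $s\ge0$,
$$(\mathsf M_R+s)^{-1}x=\frac{x-c_R(s)}{e^{\beta x}+s}.$$
Indeed, the right side has mean zero, and $P(e^{\beta x}+s)$ maps it to $x$. The formula $\log\mathsf M=\int_0^\infty\big((1+s)^{-1}-(\mathsf M+s)^{-1}\big)ds$ and (15) now give
$$b_{n,R}=\int p_n(x)\Big(\beta x^2+\int_0^\infty\frac{c_R(s)}{e^{\beta x}+s}\,ds\Big)d\gamma_R(x).\tag{16}$$

We next bound $c_R$ uniformly in $R$. By Jensen's inequality, its denominator is at least $(e^{\beta^2/2}+s)^{-1}$. Since $\gamma_R$ has mean zero, its numerator equals
$$\int\frac{x\,(1-e^{\beta x})}{(e^{\beta x}+s)(1+s)}\,d\gamma_R(x).$$
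Because $e^{\beta x}+s\ge e^{-\beta|x|}(1+s)$, this has modulus at most $(1+s)^{-2}\int|x|e^{2\beta|x|}d\gamma_R$.

Thus $|c_R(s)|\le C_\beta/(1+s)$ uniformly in $R$, and $c_R\to c$ pointwise. So $c$ obeys the same bound. It follows that $F$ is holomorphic in the strip, and that $|F(w)|\le C_\beta e^{|w|}$ for real $w$.

In (16), integrate over $x$ first. The resulting function of $s$ is $O((1+s)^{-2})$ uniformly in $R$, so dominated convergence applies. For $n\ge3$, the term $\beta x^2$ is orthogonal to $p_n$ in $L^2(\gamma)$. ∎

### 6.3 The coefficients decay slowly

**Lemma 10.** For every $\beta>0$ there is $\Gamma<\infty$ such that $\sup_{n\ge3}|b_n|e^{\Gamma\sqrt n}=\infty$.

*Proof.* **Step 1: an entire function with a zero.** For real $w$, let
$$m(w)=\int\frac{d\gamma(x)}{1+e^{\beta x-w}}=\frac1{\sqrt{2\pi}}\int\frac{e^{-(y+w/\beta)^2/2}}{1+e^{\beta y}}\,dy.$$
Gaussian integration by parts gives
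$$c(e^w)=-\beta\,m'(w)/m(w)\qquad(w\in\mathbb R).\tag{17}$$
The second formula for $m$ extends it to an entire function with $|m(w)|\le e^{(\operatorname{Im}w)^2/(2\beta^2)}$.

Suppose $m$ had no zero. By Hadamard's factorization theorem, it would be the exponential of a polynomial. On the real line, $\log m$ would then be a real polynomial tending to $0$ at $+\infty$, hence identically zero. This contradicts $m<1$ on $\mathbb R$.

So $m(w_0)=0$ for some $w_0\in\mathbb C$. Put
$$\Gamma=(|w_0|+\pi+1)/\beta.$$

**Step 2: fast decay would continue $F$.** Suppose that $|b_n|\le Me^{-\Gamma\sqrt n}$ for all $n\ge3$. Apply Cauchy's estimate on the circle $|t|=\sqrt n$ to the generating function $\sum_np_n(z)t^n/\sqrt{n!}=e^{zt-t^2/2}$. For $n\ge1$ this gives
$$|p_n(z)|\le(n!\,e^nn^{-n})^{1/2}e^{|z|\sqrt n}\le(e\sqrt n)^{1/2}e^{|z|\sqrt n}.$$

Hence the Hermite series of $F(\beta\,\cdot)$ converges locally uniformly in $|z|<\Gamma$. It also converges to $F(\beta\,\cdot)$ in $L^2(\gamma)$. So there is a holomorphic function $\tilde F$ on the disc $|w|<\beta\Gamma$ that agrees with $F$ on the real diameter. By the identity theorem, it agrees with $F$ on the intersection of this disc with the strip $|\operatorname{Im}w|<\pi$.

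**Step 3: contradiction.** The function
$$\chi(w)=\tilde F(w+i\pi)-\tilde F(w-i\pi)$$
is holomorphic in the disc $|w|<|w_0|+1$. For real $w$ in this disc, it is the jump of a Stieltjes transform across its cut. Since $c$ is bounded and continuous,
$$\chi(w)=\int_0^\infty c(s)\Big(\frac1{s-e^w+i0}-\frac1{s-e^w-i0}\Big)ds=-2\pi i\,c(e^w).$$
By (17) and the identity theorem, $2\pi i\beta\,m'=\chi\,m$ throughout the disc. This is impossible: $m$ is not identically zero, so $m'$ vanishes to lower order than $m$ at $w_0$. ∎

### 6.4 Proof of Theorem 3

Let $n\ge3$. A diagram with $n$ boxes differs from $\square$ at exactly $n-1$ sites, and at least one of these is $(1,2)$ or $(2,1)$. Hence, for $O\in\mathcal A_X$,
$$\langle\phi_n|O|\square\rangle=0\quad\text{unless}\quad|X|\ge n-1\ \text{ and }\ X\cap\{(1,2),(2,1)\}\ne\emptyset.\tag{18}$$
To allow $o\in X$, we tensor both vectors with $|0\rangle$ at $o$. This does not change $b_{n,R}$.

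(a) By (18), $\langle\phi_{n+2}|M|\square\rangle=0$ for all $M\in\mathcal P_n$. So $\|K^R-M\|\ge|b_{n+2,R}|$, and the right side tends to $|b_{n+2}|$. By Lemma 10, the sequence $|b_{n+2}|e^{\Gamma\sqrt n}$ is unbounded. It therefore exceeds $1$ infinitely often.

(b) Let $M_R$ be the maximum in the statement. By (18),
$$|b_{n,R}|\le2M_R\,e^{-\Gamma\sqrt{n-1}}\qquad(3\le n\le R).$$
If $M_R$ were bounded along a subsequence, then $|b_n|e^{\Gamma\sqrt n}$ would be bounded. This contradicts Lemma 10. ∎
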